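# Minkowski bounds for the finite ℓ-subgroups of the Cremona groups of higher rank

Claude

*Autonomous unpublished manuscript*

Let $k$ be a field of characteristic $0$ and let $\ell$ be a prime number. Write $\mathrm{Cr}_r(k)=\mathrm{Aut}_k\,k(X_1,\dots,X_r)$, and let $M_r(k,\ell)$ be the supremum of the integers $n$ such that $\mathrm{Cr}_r(k)$ has a subgroup of order $\ell^n$.

Serre [Se 09, Theorem 2.1] computed $M_2(k,\ell)$ from two cyclotomic invariants $t$ and $m$. He asked for bounds in higher rank. His question 6.4 is whether

$$M_3(k,\ell)=M_1(k,\ell)+M_2(k,\ell).$$

For finitely generated $k$, Prokhorov and Shramov [PS 14], together with Birkar [Bi 21], showed that the finite subgroups of $\mathrm{Cr}_r(k)$ have bounded order; their bound is not explicit. Zaitsev [Za 26] proved that the finite subgroups of $\mathrm{Cr}_3(\mathbf Q)$ have order $<10^{17}$. When $\ell>r+1$, the finite $\ell$-subgroups are abelian of rank $\le r$ (Xu [Xu 20]), and Haution [Ha 26] obtains $M_r(k,\ell)\le rm$. For the primes $\ell\le r+1$, Haution embeds them in a linear group of degree $r\ell^{s}$, where $s=[r/(\ell-1)]$.

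We give exact values for these small primes. For example:

**Theorem.** a) *The largest finite $2$-subgroups of $\mathrm{Cr}_3(\mathbf Q)$ have order $2^{10}$, and the largest finite $3$-subgroups have order $3^4$.*

b) *Suppose that $k$ has exactly $\ell^m>2$ roots of unity of $\ell$-power order. If $m\ge 13s^2$, then*

$$M_r(k,\ell)=rm+\Big[\frac r{\ell-1}\Big]+\Big[\frac r{\ell(\ell-1)}\Big]+\Big[\frac r{\ell^2(\ell-1)}\Big]+\cdots$$

The full statements are in §2. They include an estimate valid for all $r$ and $m$, whose error term is independent of $k$. The invariants $t$ and $m$ are recalled in §1, and large subgroups are built in §3. The upper bounds in arbitrary rank (§4) come from congruences between Euler characteristics and use no classification of varieties. Minimal models are needed only in rank $3$ (§5). The cases not settled here are listed in §6.

## 1. The cyclotomic invariants

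We write $v$ for the $\ell$-adic valuation, and $v(A)=v(|A|)$ for a finite group $A$.

### 1.1. The numbers $t$ and $m$

We follow [Se 09, §1]. Let $z\in\bar k$ be a root of unity of order $\ell$ if $\ell>2$, and of order $4$ if $\ell=2$. Put $t=[k(z):k]$. Let $m$ be the supremum of the $n$ such that

- $\zeta_{\ell^n}\in k(z)$, if $\ell>2$;
- $\zeta_{2^n}+\zeta_{2^n}^{-1}\in k$, if $\ell=2$.

Thus $\ell^m>2$. We assume throughout that $m$ is finite.

### 1.2. The condition $(*)$

The exact results concern the pairs $(k,\ell)$ satisfying

$(*)$ $\quad t\le 2$, and $k(z)$ has exactly $\ell^m$ roots of unity of $\ell$-power order.

For odd $\ell$ this only says $t\le2$, so it always holds for $\ell=3$. For $\ell=2$ it holds if $k$ contains $\sqrt{-1}$ or is formally real. It fails for $\mathbf Q(\sqrt{-2})$.

## 2. Statement of the main theorems

### 2.1. Notation

For $r\ge1$, put

$$s=[r/(\ell-1)],\qquad N_r(k,\ell)=rm+s+v(s!).$$

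The number $s+v(s!)$ is Minkowski's exponent for the finite $\ell$-subgroups of $\mathbf{GL}_r(\mathbf Z)$.

### 2.2. Arbitrary rank

**Theorem 2.1.** *Assume $(*)$.*

(i) *One has*
$$N_r(k,\ell)\le M_r(k,\ell)\le rm+s+\min\big(s^2,\ r[\log_\ell 2r]\big).$$

(ii) *The equality $M_r(k,\ell)=N_r(k,\ell)$ holds if $m\ge13s^2$. It also holds if $s=1$ and $m\ge2$.*

For a given rank, the equality therefore holds outside a finite set of pairs $(\ell,m)$.

### 2.3. Rank 3

**Theorem 2.2.** *Assume $(*)$, and that $(\ell,t,m)\ne(2,1,2)$. Then $M_3(k,\ell)=M_1(k,\ell)+M_2(k,\ell)$. Explicitly,*

$$M_3(k,\ell)=\begin{cases}3m+4&\text{if }\ell=2,\\ 5&\text{if }\ell=3\text{ and }t=m=1,\\ 3m+1&\text{if }\ell=3\text{ and }(t,m)\neq(1,1),\\ 3m&\text{if }\ell>3.\end{cases}$$

*If $(\ell,t,m)=(2,1,2)$, then $M_3(k,2)$ is $10$ or $11$.*

The last line of the formula, like the case $s=0$ of Theorem 2.1, also follows from [Ha 26].

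### 2.4. Example: $k=\mathbf Q$

Here $(t,m)=(2,2)$ for $\ell=2$, and $(t,m)=(2,1)$ for $\ell=3$. Hence $M_3(\mathbf Q,2)=10$ and $M_3(\mathbf Q,3)=4$.

### 2.5. Remarks

1. Some condition on $m$ is needed in Theorem 2.1 (ii). If $\ell=3$ and $t=m=1$, the Fermat cubic surface is $k$-rational and has an automorphism group of order $3^4$ [Se 09, §3.1]. Products of such surfaces give $M_r(k,3)\ge N_r(k,3)+s$.

2. All our upper bounds hold for groups acting on geometrically rationally connected varieties. In this larger class the value $11$ is attained, by the Fermat quartic threefold. So is the bound $r+2$ of Theorem 2.1 (i) for $s=t=m=1$: take the Fermat hypersurface of degree $\ell$ in $\mathbf P_\ell$, multiplied by copies of $\mathbf P_1$.

3. If $(*)$ fails, one still gets upper bounds by applying the theorems to $k(z)$.

## 3. Proof of the lower bounds

We use the construction of [Se 09, §3.2]. Let $T_1$ be $\mathbf G_m$ if $t=1$, and the norm one torus of $k(z)/k$ if $t=2$. It is a $k$-rational curve, and $T_1(k)$ has an element of order $\ell^m$.

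The group $(\mathbf Z/\ell^m)^r\rtimes\mathbf{GL}_r(\mathbf Z)$ acts faithfully on $T_1^r$, so it embeds in $\mathrm{Cr}_r(k)$. The wreath product $(\mathbf Z/\ell)\wr S_s$ acts faithfully on $\mathbf Z[\zeta_\ell]^s$, so it embeds in $\mathbf{GL}_r(\mathbf Z)$. This gives $M_r\ge N_r$.

The inclusion $\mathrm{Cr}_1(k)\times\mathrm{Cr}_2(k)\subset\mathrm{Cr}_3(k)$ gives $M_3\ge M_1+M_2$. By [Se 09], this sum has the values displayed in Theorem 2.2.

## 4. Proof of Theorem 2.1: upper bounds

### 4.1. Generalization

Call a finite $\ell$-group *admissible* (in dimension $r$, over $k$) if it acts faithfully on a smooth projective $k$-variety $X$ of dimension $r$ which is geometrically rationally connected. Such a variety has $H^i(X,\mathcal O_X)=0$ for $i>0$.

By equivariant resolution of singularities, the finite $\ell$-subgroups of $\mathrm{Cr}_r(k)$ are admissible. Admissibility is preserved by extensions of $k$ and passes to subgroups. It also passes to quotients $A/N$: take an equivariant resolution of $X/N$.

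We bound the orders of admissible groups. In this section we replace $k$ by $k(z)$, and then by the fixed field of a Sylow pro-$\ell$-subgroup of its absolute Galois group. By $(*)$, this does not change $m$. So $\mathrm{Gal}(\bar k/k)$ is a pro-$\ell$-group, and $k$ has exactly $\ell^m$ roots of unity of $\ell$-power order.

We shall use two known facts.

**(4.1.1)** *$X$ has a Chern number of valuation $\le s$.*

Indeed $\chi(X,\mathcal O_X)=1$, and the denominator of the $r$-th Todd polynomial has valuation $s$ [Hi 66, Lemma 1.7.3]. This way of using the Todd genus comes from [Ha 19], [Xu 20] and [KZ 24].

To a monomial $c=c_{i_1}\cdots c_{i_p}$ of degree $r$ we attach the class $x_c=\prod_j\gamma^{i_j}([T_X]-r)$ in equivariant $K$-theory, where the $\gamma^i$ are Grothendieck's operations. Its ordinary Chern character is $c$.

**(4.1.2)** *Every irreducible $k$-representation of a finite $\ell$-group is induced from one of degree $1$.* In particular its degree is a power of $\ell$.

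By Roquette [Ro 58], it suffices to check this for cyclic, dihedral, semidihedral and quaternion groups. For these it follows from $z\in k$.

### 4.2. Groups of given exponent

The following is a geometric form of Schur's averaging argument (cf. [Se 07, §2]).

**Proposition 4.1.** *If a finite group $A$ of exponent dividing $e$ acts faithfully on $X$, then $|A|$ divides $e^r\deg c$ for every Chern monomial $c$ of degree $r$.*

*Proof.* Let $\psi^e$ be the Adams operation, and let $\Theta$ be the character of the virtual representation $\chi(X,\psi^ex_c)$ of $A$. By Riemann–Roch, $\Theta(1)=e^r\deg c$.

Let $g\neq1$. The Lefschetz–Riemann–Roch formula [Do 69] writes $\Theta(g)$ as a sum of integrals over the geometric components $Z$ of $X^g$. Each integrand is a multiple of the $g$-equivariant Chern character of $(\psi^ex_c)|_Z$. The operation $\psi^e$ raises the eigenvalues of $g$ to the power $e$, which makes them equal to $1$. So this equivariant Chern character is $e^rc|_Z$, and it vanishes because $\dim Z<r$.

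Thus $\Theta$ vanishes outside $1$, and $|A|$ divides $\Theta(1)$. ∎

### 4.3. Abelian groups

For an abelian $\ell$-group $B=\prod_{i=1}^N\mathbf Z/e_i$, put

$$o_i=\min(e_i,\ell^m),\qquad d_i=e_i/o_i,\qquad \omega(B)=\sum_i d_i(1-1/o_i).$$

When all $d_i$ are $1$, this is the "complexity" used by Loginov [Lo 26] for complex varieties of dimension $\le3$. For elementary abelian groups, the next inequality is that of Kollár and Zhuang [KZ 24]. What matters here is its dependence on $k$, through the $d_i$.

**Proposition 4.2.** (a) *If $B$ is admissible, then $\omega(B)\le r$.*

(b) *The inequality is strict if $\ell=2$, $r$ is odd, all $e_i\ge4$, and $B$ is admissible over a field $k_0\neq k$ with $k=k_0(\sqrt{-1})$.*

*Proof.* We compute a function in two ways and compare degrees, as in the Chevalley–Warning theorem.

*The function.* Let $\theta_i$ be a faithful character of the $i$-th factor, viewed as a character of $B$. Its values generate an extension $k_i$ of $k$ of degree $d_i$. Choose an eigenfunction $h_i\in k_i(X)^*$ for $\theta_i$, and put $f_i=N_{k_i/k}(h_i)$. The character of $f_i$ is a power of $\theta_i$. It has order $o_i$, because the norm of a primitive $e_i$-th root of unity is a primitive $o_i$-th root of unity (recall that $\ell^m>2$).

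Choose a smooth projective model $Y$ of $k(X)^B$ such that the normalization $\pi:X'\to Y$ of $Y$ in $k(X)$ is étale outside a normal crossings divisor. Then $X'$ has quotient singularities, hence rational singularities, and $H^i(X',\mathcal O)=0$ for $i>0$.

For $b\in\mathbf Z^N$, let $L_b\subset\pi_*\mathcal O_{X'}$ be the eigensheaf for the character of $\prod f_i^{b_i}$. Put $F(b)=\chi(Y,L_b)\bmod\ell$. Then $F(b)=1$ if $o_i\mid b_i$ for all $i$, and $F(b)=0$ otherwise. By Lucas's congruence,

$$F(b)=\prod_i\binom{b_i-1}{o_i-1}.\tag{4.3.1}$$

*Weights.* The functions $\binom bp=\prod_i\binom{b_i}{p_i}$ from $\mathbf Z^N$ to $\mathbf F_\ell$ are linearly independent. Put $u_i=d_i/o_i$, and give $\binom bp$ the weight $\sum p_iu_i$. The weight of a linear combination is the largest weight occurring in it. The weight of a product is at most the sum of the weights of its factors.

By (4.3.1), $F$ has weight $\sum(o_i-1)u_i=\omega(B)$. We show that its weight is $\le r$.

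*The sheaves $L_b$.* Let $\Delta_j$ run through the prime divisors of $Y$ over $k$. The number $\delta_j$ of geometric components of $\Delta_j$ is a power of $\ell$. For such a component $E$, the order $\mathrm{ord}_E(h_i)\in e_i^{-1}\mathbf Z$ is defined, since $h_i^{e_i}\in\bar k(Y)$.

Let $\sigma$ be a Galois automorphism which raises the $e_i$-th roots of unity to the power $q$. Then $\sigma(h_i)/h_i^q\in\bar k(Y)$, so

$$\mathrm{ord}_E(h_i)\equiv q\,\mathrm{ord}_{\sigma E}(h_i)\pmod{\mathbf Z}.\tag{4.3.2}$$

Sum over the components of $\Delta_j$, choosing $\sigma$ with $v(q-1)=m$. This shows that

$$n_{ij}=o_i\sum_{E\subset\Delta_j}\mathrm{ord}_E(h_i)$$

is an integer. The order of $f_i$ along $\Delta_j$ is $u_in_{ij}/\delta_j$. Hence

$$L_b\simeq\mathcal O_Y\Big(\sum_j\lfloor\lambda_j(b)\rfloor\Delta_j\Big),\qquad \lambda_j(b)=\sum_i\frac{u_in_{ij}}{\delta_j}\,b_i .$$

Put $y_j=[\mathcal O_Y(\Delta_j)]-1$. With multi-indices $a=(a_j)$, we get the finite expansion

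$$F(b)=\sum_a\chi(Y,y^a)\prod_j\binom{\lfloor\lambda_j(b)\rfloor}{a_j}.\tag{4.3.3}$$

Assertion (a) follows from the next two claims.

*First claim: $\chi(Y,y^a)\equiv0\pmod\ell$ if $\sum a_j\delta_j>r$.*

Over $\bar k$, the class $\prod_j\big(\prod_{E\subset\Delta_j}([\mathcal O(E)]-1)\big)^{a_j}$ has more than $r$ factors of rank $0$, so its Euler characteristic is $0$. Expand each of its $\sum a_j$ blocks as a sum over the sets of components of $\Delta_j$. The pro-$\ell$-group $\mathrm{Gal}(\bar k/k)$ permutes the resulting terms, preserving signs and Euler characteristics. Modulo $\ell$, only the fixed terms count. In these, every set is empty or full, and their sum is congruent to $y^a$.

*Second claim: $\binom{\lfloor\lambda_j(b)\rfloor}{a_j}$ has weight $\le a_j\delta_j$. Its part of weight $a_j\delta_j$ is $\sum_p\big(\prod_in_{ij}^{p_i}\big)\binom bp$, summed over the $p$ of that weight.*

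Let $Q$ be a power of $\ell$ such that the numbers $Q_i=Qu_i/\delta_j$ are integers. In $\mathbf F_\ell[[T]]$ we have

$$(1+T)^{Q\lambda_j(b)}=\prod_i(1+T^{Q_i})^{n_{ij}b_i}=\prod_i\sum_{p_i\ge0}\binom{b_i}{p_i}\big(n_{ij}T^{Q_i}+\cdots\big)^{p_i}.$$

The left side equals $(1+T^Q)^{\lfloor\lambda_j(b)\rfloor}(1+T)^\nu$ with $0\le\nu<Q$. Comparing the coefficients of $T^{Qa_j}$ proves the claim.

*Proof of* (b). Take $X$ and $Y$ over $k_0$. The group $\mathrm{Gal}(k/k_0)$ acts on the $\Delta_j$ by an involution $j\mapsto j'$. Formula (4.3.2), with $q\equiv-1\pmod 4$, gives $n_{ij}\equiv-n_{ij'}\pmod4$. So $n_{ij}\equiv n_{ij'}\pmod 2$, and $n_{ij}$ is even if $j=j'$.

The part of weight $r$ in (4.3.3) comes from the $a$ with $\sum a_j\delta_j=r$. By the second claim, such an $a$ contributes $0$ if $a_j>0$ for some $j=j'$. The involution permutes the remaining $a$ and preserves their contributions. It fixes none of them, since $r$ is odd. Hence $F$ has no part of weight $r$. ∎

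**Corollary 4.3.** *Let $B$ be abelian and admissible.*

(a) *Its exponent divides $\ell^{m+[\log_\ell2r]}$.*

(b) *If $B$ contains $(\mathbf Z/\ell^{s+2})^r$, then it has rank $r$ and exponent dividing $\ell^m$.*

*Suppose now that the exponent of $B$ divides $\ell^m$.*

(c) *One has $v(B)\le rm/(1-\ell^{-m})$, and hence $v(B)\le rm+s$.*

(d) *If $B$ has rank $r+j>r$, then $v(B)\le rm-j(m-2s-4)$.*

(e) *If $s=1$ and $m\ge2$, then $v(B)\le rm$.*

*Proof.* Each cyclic factor contributes at least $d_i(1-1/\ell)\ge d_i/2$ to $\omega(B)$. This gives (a), and shows that the rank is at most $r+s\le2r$. Note also that $\ell^{s+2}\ge4(\ell-1)(s+1)>4r$.

In (b), there are $r$ factors which each contribute more than $1-1/(2r)$. A further factor would add at least $1/2$, and a factor with $d_i>1$ would contribute at least $3/2$. Both are impossible.

For (c), use that $a/(1-\ell^{-a})$ increases with $a$, and that $m/(\ell^m-1)\le1/(\ell-1)$.

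In (d) we have $\sum1/e_i\ge j$. The terms with $e_i>\ell^{s+2}$ add up to less than $1/2$. So at least $2j$ factors have order $\le\ell^{s+2}$, and $v(B)\le(r-j)m+2j(s+2)$.

In (e) we may assume that the rank is $r+1$, so that $\sum1/e_i\ge1$. Since $r\le2\ell-3$, we have $1/\ell+r/\ell^2<1$. Hence two factors have order $\ell$, and $v(B)\le(r-1)m+2\le rm$. ∎

By (4.1.1), Proposition 4.1 and Corollary 4.3 (a), every admissible $A$ satisfies

$$v(A)\le rm+s+r[\log_\ell2r].$$

### 4.4. An abelian subgroup of small index

Let $A$ be admissible. Let $\Phi(A)$ be the intersection of the kernels of the homomorphisms $A\to k^*$. Let $C$ be the group of elements of $\Phi(A)$ which are central in $A$ and have order dividing $\ell$. A representation of $A$ which is faithful on $C$ is faithful on $\Phi(A)$. The idea of controlling $A$ through its central characters is borrowed from Karpenko and Merkurjev [KM 08].

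**Lemma 4.4.** (a) *The rank of $C$ is at most $s$.*

(b) *Every character of $C$ occurs in an irreducible $k$-representation of $A$ of degree $\le\ell^s$.*

*Proof.* Let $Y$ be an equivariant resolution of $X/C$, and let $\pi:X'\to Y$ be its normalization in $k(X)$. For a character $\theta$ of $C$, the eigensheaf $L_\theta\subset\pi_*\mathcal O_{X'}$ is reflexive of rank $1$, hence invertible. It is $A$-linearized, and $C$ acts on it by $\theta$.

(a) Let $\theta_1,\dots,\theta_\rho$ be a basis of the characters of $C$. The function $P(b)=\chi(Y,\bigotimes L_{\theta_i}^{b_i})$ is an integer-valued polynomial of degree $\le r$, with $P(0)=1$.

If $b\notin\ell\mathbf Z^\rho$, then $C$ acts on the cohomology groups by a nontrivial character. As $C\subset\Phi(A)$, these groups have no constituent of degree $1$. By (4.1.2), $\ell$ divides $P(b)$. So the sum of the $P(b)$ over $0\le b_i<\ell$ is prime to $\ell$.

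But $\sum_{b=0}^{\ell-1}\binom bp=\binom\ell{p+1}$ is divisible by $\ell$ unless $p=\ell-1$. Hence $\prod\binom{b_i}{\ell-1}$ occurs in the binomial expansion of $P$, and $\rho(\ell-1)\le r$.

(b) Apply (4.1.1) to $Y$. The virtual representation $\chi(Y,L_\theta\otimes x_c)$ has degree $\deg c$, of valuation $\le s$, and $C$ acts on it by $\theta$. One of its constituents has degree not divisible by $\ell^{s+1}$. We conclude by (4.1.2). ∎

**Proposition 4.5.** *An admissible group $A$ has an abelian subgroup of exponent dividing $\ell^m$ and of index $\le\ell^{s^2}$.*

*Proof.* Say that a group has *level* $\le j$ if it acts faithfully on a sum of irreducible $k$-representations of degree $\le\ell^j$. By Lemma 4.4 (b), $A$ has level $\le s$. Level $0$ means abelian of exponent dividing $\ell^m$. It is therefore enough to show that an admissible group $H$ of level $\le j$, with $j\ge1$, has a subgroup of index $\le\ell^s$ and level $\le j-1$.

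By Lemma 4.4 (a), applied to $H$, we can select at most $s$ of the given representations $V_i$ whose sum is faithful on $\Phi(H)$. We may assume that they have degree $>1$. By (4.1.2), $V_i$ is induced from a normal subgroup $H_i$ of index $\ell$, so its constituents over $H_i$ have degree $\le\ell^{j-1}$.

The $V_i$, together with the representations of $H$ of degree $1$, form a faithful family. So $\bigcap H_i$ has the required properties. ∎

With Corollary 4.3 (c), this gives $v(A)\le rm+s+s^2$, which completes the proof of Theorem 2.1 (i). It also proves (ii) for $s=0$. Corollary 4.3 (e) gives (ii) for $s=1$ and $m\ge2$.

### 4.5. The case $m\ge13s^2$

We need a lifting lemma of a classical kind (cf. Maranda [Ma 53]).

**Lemma 4.6.** *Let $W$ be a group of order dividing $\ell^w$, and let $a>2w$. Every homomorphism $W\to\mathbf{GL}_r(\mathbf Z/\ell^a)$ is congruent modulo $\ell^{a-w}$ to a homomorphism $W\to\mathbf{GL}_r(\mathbf Z_\ell)$.*

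*Proof.* Choose lifts $R_g\in\mathbf{GL}_r(\mathbf Z_\ell)$, and write $R_gR_hR_{gh}^{-1}=1+\ell^a\kappa(g,h)$. Modulo $\ell^a$, $\kappa$ is a $2$-cocycle. Since $\ell^w$ kills the cohomology of $W$, we have $\ell^w\kappa\equiv-\partial\beta$ for some cochain $\beta$. Then $g\mapsto(1+\ell^{a-w}\beta(g))R_g$ is a homomorphism modulo $\ell^{2(a-w)}$. As $2(a-w)>a$, we can iterate and pass to the limit. ∎

Assume $s\ge1$ and $m\ge13s^2$, and put $w=2s^2$. Let $A$ be admissible; we may suppose $v(A)>rm$. For an abelian group $D$, write $D[n]$ for its $n$-torsion.

*A large normal abelian subgroup.* Let $D_0$ be given by Proposition 4.5, so that $v(D_0)>rm-s^2$. Since $m-2s-4\ge s^2$, Corollary 4.3 (d) shows that $D_0$ has rank $\le r$. Hence it contains $(\mathbf Z/\ell^{m-s^2})^r$.

By the Chermak–Delgado theorem [Is 08, Theorem 1.41], $A$ has a normal abelian subgroup $D$ of index $\le[A:D_0]^2\le\ell^w$. It contains the $\ell^w$-th powers of the elements of $D_0$. By Corollary 4.3 (b), it has rank $r$ and exponent dividing $\ell^m$. As $v(D)>rm-w$, we get $D[\ell^{m-w}]\simeq(\mathbf Z/\ell^{m-w})^r$.

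*The linear part.* Apply Lemma 4.6 to the action of $A/D$ on $D[\ell^{m-w}]$. We obtain a homomorphism $A\to\mathbf{GL}_r(\mathbf Z_\ell)$ whose kernel $H$ contains $D$ and centralizes $Z=D[\ell^{m-2w}]$.

Its traces lie in $\mathbf Q_\ell\cap\mathbf Q(\mu_{\ell^\infty})=\mathbf Q$. By Schur's theorem [Se 07, Theorem 2], Minkowski's bound holds for finite linear $\ell$-groups with rational traces. So

$$v(A/H)\le s+v(s!).$$

*The kernel.* It remains to prove $v(H)\le rm$. For $g\in H$, Corollary 4.3 (b) shows that the abelian group $\langle g,Z\rangle$ has rank $r$ and exponent dividing $\ell^m$. Hence $g^{\ell^m}=1$, and $g\in Z$ as soon as $g^{\ell^{m-2w}}=1$. Since $5w\le m$, the subgroup $Z_1=D[\ell^{3w}]$ consists of all the elements of $H$ of order dividing $\ell^{3w}$.

The $\ell^{2w}$-th powers of the elements of $D$ lie in $Z$. So the image of $D$ in $H/D[\ell^{2w}]$ is central, of index $n\le\ell^w$. The transfer to this central subgroup is $g\mapsto g^n$, and it kills the commutator subgroup. It follows that $[H,H]\subset Z_1$.

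Thus $H/Z_1$ is abelian and admissible, of exponent dividing $\ell^{m-3w}$. It contains $Z/Z_1\simeq(\mathbf Z/\ell^{m-5w})^r$, and $m-5w\ge3s^2\ge s+2$. By Corollary 4.3 (b) it has rank $r$. Therefore

$$v(H)\le3wr+(m-3w)r=rm.$$

This proves Theorem 2.1.

## 5. Proof of Theorem 2.2

We return to the original field $k$. By Theorem 2.1, only two cases remain: $\ell=3$ with $(t,m)=(2,1)$, and $\ell=2$.

### 5.1. Minimal models

Let $A$ be admissible in dimension $r\le3$. The equivariant minimal model program (see [Pr 21]) gives a faithful action of $A$ on a projective, geometrically rationally connected $k$-variety $X$ of dimension $r$ with terminal singularities, of one of two types:

a) (*fibre case*) There is an equivariant morphism $X\to S$ with $0<\dim S<r$, whose base and generic fibre are geometrically rational.

b) (*Fano case*) The divisor $-K_X$ is ample, and every nonzero effective $A$-invariant divisor defined over $k$ is $\mathbf Q$-Cartier and ample.

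Terminal surfaces are smooth. Terminal threefold singularities are isolated, and we use their local description [Re 87]. Over $\bar k$, such a germ is a quotient $X'/\mu_n$, where $X'$ is smooth or is an isolated hypersurface double point, and $\mu_n$ acts freely outside the origin. If $3\mid n$, the eigenspaces of $\mu_n$ on the tangent space of $X'$ have dimension $\le2$. A finite group of automorphisms of the germ lifts to a central extension by $\mu_n$, which acts faithfully on this tangent space.

### 5.2. The case $\ell=3$, $t=2$, $m=1$

By Proposition 4.5, an admissible group of order $3^5$ in dimension $3$ would contain $(\mathbf Z/3)^4$. So it is enough to prove:

**Lemma 5.1.** *If $z\notin k$ and $r\le3$, then $B=(\mathbf Z/3)^{r+1}$ is not admissible in dimension $r$.*

*Proof.* We use induction on $r$. The case $r=1$ is clear. The fibre case follows from the induction hypothesis, applied to the base over $k$ and to the generic fibre over $k(S)$. So let $X$ be Fano, with $r=2$ or $3$.

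*No $g\ne1$ in $B$ fixes a divisor pointwise.* Otherwise, the union $F$ of the divisors fixed by $g$ is $B$-invariant and defined over $k$, hence ample. Over $\bar k$, write $F=F'\cup F''$, according as $g$ acts on the normal direction by $z$ or by $z^{-1}$. The Galois group exchanges $F'$ and $F''$, so both are nonempty.

The fixed locus of $g$ is smooth wherever $X$ is smooth, so $F'$ and $F''$ meet only at singular points of $X$. On $X$ if $r=2$, or on a general hyperplane section if $r=3$, we obtain a disconnected ample divisor on a smooth projective surface. This is impossible.

*Some $g\neq 1$ does fix a divisor.* We work over $\bar k$. An abelian $\ell$-group acting on a smooth projective rationally connected variety has an orbit of size $\le\ell^s$ [KZ 24, Proposition 8]. Applying this to a resolution, we find a subgroup $B_0\simeq(\mathbf Z/3)^r$ fixing a point of $X$. If the point is smooth, $B_0$ is the full diagonal group $\mu_3^r$, which contains reflections.

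Otherwise $r=3$, and we write the germ as $X'/\mu_n$. The lifted group is abelian. Indeed, the extension splits if $3\nmid n$; and if $3\mid n$, its Sylow $3$-subgroup preserves eigenspaces of dimension $\le2$ and is therefore diagonalizable. In suitable formal coordinates $x_1,\dots,x_d$, with $d=3$ or $4$, we thus have $B_0\subset T=\mathbf G_m^d/\mu_n$.

Let $T_i\subset T$ be the image of the $i$-th factor. That factor maps isomorphically onto $T_i$, since $\mu_n$ acts freely outside the origin. If $B_0$ contains some $T_i[3]$, this subgroup fixes the divisor $x_i=0$. This settles the case $d=3$, where $B_0=T[3]$.

Let $d=4$, and let $f$ be a semi-invariant equation of $X'$. The group $B_0$ is the kernel, in $T[3]$, of a character $(u_1,\dots,u_4)$ of $T$. By the preceding remark, we may assume that no $u_i$ is divisible by $3$. The exponents of any two monomials of $f$ differ, modulo $3$, by a multiple of $(u_1,\dots,u_4)$.

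After renumbering, $f$ contains $x_1^2$ or $x_1x_2$. It then contains no monomial in $x_2,x_3$ alone: the difference of exponents would have last coordinate $0$ and first coordinate prime to $3$. Hence $X'$ contains the plane $x_1=x_4=0$. The image of this plane is fixed by the two-dimensional torus $T_1T_4$, which meets $B_0$ nontrivially. ∎

### 5.3. The case $\ell=2$: two lemmas

Put $\varepsilon=1$ if $(t,m)=(1,2)$, and $\varepsilon=0$ otherwise. For $A$ admissible in dimension $3$, we must prove

$$v(A)\le3m+4+\varepsilon.\tag{5.3.1}$$

**Lemma 5.2.** *An abelian subgroup $B$ of $A$ has exponent dividing $2^{m+1+\varepsilon}$, and $v(B)\le3m+1+\varepsilon$. If $B$ has rank $\le3$, then $v(B)\le3m+\varepsilon$.*

*Proof.* We may assume that $\mathrm{Gal}(\bar k/k)$ is a pro-$2$-group. Proposition 4.2, over $k(z)$, gives $\omega(B)\le3$.

Let $m\ge3$. A factor of order $\ge2^{m+2}$ contributes at least $7/2$, so there is none. A factor of order $2^{m+1}$ contributes at least $7/4$. If there is one, the rest of $B$ is cyclic of order $\le2^m$ or is contained in $\mathbf Z/4\times\mathbf Z/2$, so $v(B)\le2m+1$. If there is none, then $v(B)\le 3m$ when the rank is $\le3$, and Corollary 4.3 (c) gives $v(B)<3m+2$ in general.

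Let $m=2$. Factors of order $2,4,8,16$ contribute $\frac12,\frac34,\frac32,3$. The bounds with $\varepsilon=0$ then hold except for

$$\mathbf Z/16,\qquad\mathbf Z/8\times(\mathbf Z/4)^2,\qquad(\mathbf Z/4)^4 .$$

These three groups satisfy the bounds with $\varepsilon=1$. They all have $\omega=3$, so Proposition 4.2 (b) excludes them when $t=2$. ∎

**Lemma 5.3.** *Suppose that, on some $A$-equivariant model over $\bar k$, a subgroup $A'$ of index $\le2$ preserves a rational subvariety of dimension $\le2$ which meets the smooth locus. Then* (5.3.1) *holds.*

*Proof.* After blowing up and resolving, we may assume that the subvariety is a smooth rational surface $D$ in a smooth projective threefold. The kernel $I$ of the action of $A'$ on $D$ is cyclic. Put $G=A'/I$, and contract $D$ equivariantly to a surface $D_0$ which is a conic bundle or a Del Pezzo surface.

Suppose first that $D_0$ is a Del Pezzo surface of degree $4$. Then $G$ acts on the pencil of quadrics containing $D_0$, with kernel in $(\mathbf Z/2)^4$. It permutes the five singular quadrics and fixes one of them, so its image is cyclic of order $\le4$. Hence $v(G)\le6$, and Lemma 5.2 gives

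$$v(A)\le1+6+(m+1+\varepsilon)\le3m+4+\varepsilon.$$

In the other cases, $G$ has an orbit of size $\le4$ on $D_0$. For a Del Pezzo surface, this is because the topological Euler characteristic $12-K^2$ is not divisible by $8$. For a conic bundle, note that a $2$-group acting on a reduced conic has an orbit of size $\le2$; apply this to the base and then to a fibre.

The stabilizer of a point embeds in $\mathbf{GL}_2(\bar k)$, so it has an abelian subgroup $G_0$ of index $\le2$. An abelian group keeps a fixed point when a smooth point is blown up. Hence $G_0$ fixes a point $x$ of $D$.

The inverse image of $G_0$ in $A'$ acts faithfully on the sum of $T_xD$ and the normal line at $x$. It is therefore abelian of rank $\le3$. Its index in $A$ is at most $16$, and Lemma 5.2 applies. ∎

### 5.4. The case $\ell=2$: end of the proof

In the fibre case, $k(S)$ has the same invariants $t,m$ as $k$. The bound for conics is $m+1$, and the bound for geometrically rational surfaces is $2m+3$ [Se 09, §4.3 and Theorem 4.1]. Adding them gives (5.3.1).

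Let $X$ be Fano, and put $h=\dim H^0(X,-K_X)$. By Kawamata–Viehweg vanishing, $h=\chi(X,\mathcal O(-K_X))$.

#### 5.4.1. The group $A$ fixes a point of $X(\bar k)$

By §5.1, $A$ is a quotient of a finite $2$-subgroup of $\mathbf{GL}_4(\bar k)$. Such a group is monomial, so $A$ has an abelian subgroup of index $\le8$. Lemma 5.2 gives (5.3.1).

From now on we assume that $A$ has no fixed point.

#### 5.4.2. The number $h$ is even

Let $f:\widetilde X\to X$ be an equivariant resolution which is an isomorphism over the smooth locus. Consider the cokernel of the injection $f_*\mathcal O(-K_{\widetilde X})\to\mathcal O(-K_X)$, and the higher direct images of $\mathcal O(-K_{\widetilde X})$. These are equivariant sheaves with finite support. Their lengths are even, because all orbits have even size. So

$$\chi(\widetilde X,-K_{\widetilde X})=\tfrac12c_1(\widetilde X)^3+3$$

is even, and $v(c_1^3)=1$.

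If $\varepsilon=0$, Proposition 4.1 and Lemma 5.2 give $v(A)\le1+3(m+1)$.

Let $\varepsilon=1$. If $A$ has a normal subgroup $(\mathbf Z/2)^2$, its centralizer has index $\le2$. This centralizer has no element of order $16$, since $\omega(\mathbf Z/16\times\mathbf Z/2)>3$. Proposition 4.1 then gives $v(A)\le1+(1+9)=11$. If there is no such normal subgroup, $A$ is cyclic, dihedral, semidihedral or quaternion, and $v(A)\le5$.

#### 5.4.3. The number $h$ is odd

The irreducible $k$-representations of $A$ have degree a power of $2$. So $H^0(X,-K_X)$ contains an invariant line, which gives an $A$-invariant divisor $S\in|-K_X|$ defined over $k$. We examine the singularities of $(X,S)$, following the method used by Prokhorov [Pr 14] for elementary abelian groups.

*Suppose $(X,S)$ is not log canonical.* Let $\lambda<1$ be its log canonical threshold, so that $-(K_X+\lambda S)$ is ample. We work over $\bar k$.

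The ideal sheaf of any union of log canonical centres of $(X,\lambda S)$ has vanishing $H^1$, so any two centres meet. Their intersection is a union of centres [Fu 11, Theorems 2.2 and 2.4]. Hence there is a unique minimal centre, and $A$ preserves it.

By subadjunction [FG 12], this centre carries a klt log Fano structure. It is not a point, so it is a rational curve or a rational surface. Lemma 5.3 applies.

*Suppose $(X,S)$ is log canonical.* Take an equivariant dlt modification $(Y,\Delta)$ over $\bar k$. The divisor $\Delta$ is reduced, $K_Y+\Delta\sim0$, and $Y$ has rational singularities. The exact sequence

$$0\to\mathcal O(K_Y)\to\mathcal O_Y\to\mathcal O_\Delta\to0$$

shows that $\Delta$ is connected and that $\chi(\mathcal O_\Delta)=2$.

Assume first that $\Delta$ is irreducible. By adjunction, it has Du Val singularities and trivial canonical class. So $S$ is birational to a K3 surface. Let $2^\mu$ be the number of roots of unity of $2$-power order in $k$; thus $\mu=m$ if $t=1$, and $\mu=1$ if $t=2$.

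The kernel of the action of $A$ on $S$ acts faithfully on the normal line at the generic point, so its order is $\le2^\mu$. The quotient acts on the $2$-form of the K3 surface through $k^*$. By Mukai [Mu 88], the subgroup fixing this form embeds in the Mathieu group $M_{23}$, so its order is $\le2^7$. Hence

$$v(A)\le7+2\mu\le3m+4+\varepsilon.$$

Assume now that $\Delta$ is reducible. We use the standard properties of the strata of a dlt pair [Ko 13, §4.2 and §7.1]. Each stratum $V$ of $\Delta$ meets the smooth locus of $Y$ and is normal with rational singularities. It satisfies $K_V+\Delta_V\sim0$, where $\Delta_V$ is the sum of the strata of codimension $1$ in $V$. Intersections of unions of strata are reduced, so Mayer–Vietoris gives

$$\sum_V(-1)^{\dim V}\chi(\mathcal O_V)=2.\tag{5.4.1}$$

The curves among the strata have genus $\le1$. If $V$ is a surface, then $\Delta_V\ne0$ because $\Delta$ is connected, so $V$ is birationally ruled. If it is not rational, $\Delta_V$ has degree $2$ on the fibres of the ruling. A curve stratum then dominates the base, which therefore has genus $1$.

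Thus $\chi(\mathcal O_V)=1$ for the rational strata, points included, and $\chi(\mathcal O_V)=0$ for the others. By (5.4.1), the orbits of $A$ on the rational strata cannot all have size divisible by $4$. One of them has size $\le2$, and Lemma 5.3 applies.

This proves Theorem 2.2.

## 6. Remaining questions

The arguments above do not decide the following.

**6.1.** *Under $(*)$, is $M_r(k,\ell)=N_r(k,\ell)$ for all $r$ as soon as $m\ge3$?*

The threshold $13s^2$ comes from the index in Proposition 4.5, and we have no reason to think it is optimal.

**6.2.** *Is $M_3(\mathbf Q(\sqrt{-1}),2)=10$?*

A proof would have to use rationality, since the Fermat quartic threefold carries a group of order $2^{11}$.

**6.3.** *What is $M_3(k,\ell)$ when $(*)$ fails, or when $k$ has positive characteristic?*

Our method loses the dependence on $t$ when it passes to $k(z)$, and it relies on equivariant resolution of singularities.
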